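\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Almost sure periodicity of the Aubry set]{Almost sure periodicity of the Aubry set and exponential convergence of Lax-Oleinik type operators for kicked Lagrangian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Consider a time-periodic positive definite Lagrangian system, on a closed manifold of any dimension, which receives the same potential kick once in every period. We construct an explicit random potential of class $C^{2,1/50}$, with a law that depends only on the manifold, such that for each Lagrangian the Aubry set of the kicked system is almost surely one hyperbolic periodic orbit. This is a measure-theoretic form of Ma\~n\'e's conjecture. It follows that, almost surely, almost every cohomology class has a hyperbolic periodic Aubry set, and that the Lax-Oleinik type operators of Wang and Yan converge exponentially. Frenkel-Kontorova chains are given as an example.
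\end{abstract}

\maketitle

\section{Introduction}

For time-periodic Lagrangians the Lax-Oleinik semigroup may fail to converge \cite{FM}. Wang and Yan \cite{WY1} restored convergence by minimizing also over the length of the time interval. In \cite{WY2} they showed that their operators converge exponentially when the Aubry set is one hyperbolic $1$-periodic orbit. This raises the question of how often the Aubry set is a hyperbolic periodic orbit. Ma\~n\'e \cite{Man96,Man97} conjectured that it is so for potentials that are generic in the sense of Baire. A Baire generic property can, however, have probability zero. In this paper we prove that, for a suitable random potential acting by periodic kicks, the property has probability one.

Let $M$ be a closed connected smooth manifold. We embed $M$ in the open unit ball of some $\mathbb R^N$ and use the induced metric. Let $L:TM\times\mathbb R\to\mathbb R$ be a $C^\infty$ Lagrangian that satisfies Mather's hypotheses \cite{Mat}:
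\begin{itemize}
\item[(H1)] \textbf{Periodicity}. $L(x,v,t+1)=L(x,v,t)$.
\item[(H2)] \textbf{Positive definiteness}. $\partial^2L/\partial v^2>0$ everywhere.
\item[(H3)] \textbf{Superlinear growth}. $L(x,v,t)/\|v\|\to+\infty$ as $\|v\|\to+\infty$, uniformly in $(x,t)$.
\item[(H4)] \textbf{Completeness}. All solutions of the Euler-Lagrange equation are defined on $\mathbb R$.
\end{itemize}
Denote by $\phi_1:T^*M\to T^*M$ the time-one map of the Hamiltonian flow, and by $c(x,y)$ the least action of a curve $\gamma:[0,1]\to M$ from $x$ to $y$.

For $V\in C^2(M)$, the \emph{kicked system} is the system with Lagrangian $L+V(x)\sum_{n\in\mathbb Z}\delta(t-n)$. Its period map is
\[
\Phi_V(x,p)=\phi_1\big(x,p+dV(x)\big).
\]
The \emph{$V$-action} of a chain $x_0,\dots,x_n$ in $M$ is $\sum_{t=0}^{n-1}\big(c(x_t,x_{t+1})+V(x_t)\big)$. A \emph{cycle} of length $n\ge1$ is a chain with $x_n=x_0$, and we extend it periodically. Let $\lambda(V)$ be the infimum over all cycles of the action divided by the length. The \emph{excess} of a chain with $n$ steps is its action minus $n\lambda(V)$. A cycle is \emph{minimizing} for $V$ if its excess is zero. These notions make sense for every continuous $V$.

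Let $h_n(x,y)$ be the least excess of a chain with $n$ steps from $x$ to $y$. The Peierls barrier is $h=\liminf_n h_n$, and the projected Aubry set is $\{x: h(x,x)=0\}$. It is the projection of a compact $\Phi_V$-invariant set, the Aubry set. At integer times, the operators of \cite{WY1} and their limit are
\[
\tilde T_nw(y)=\min_{n\le k\le2n}\ \min_{x\in M}\big(w(x)+h_k(x,y)\big),\qquad
\bar w(y)=\min_{x\in M}\big(w(x)+h(x,y)\big).
\]

We now define the random potential. Fix a smooth $\varphi:\mathbb R^N\to[0,1]$ that equals $1$ on $[-1,1]^N$ and is supported in $(-2,2)^N$. For $j\ge1$ let $P_j=2^{-j}\mathbb Z^N\cap[-1,1]^N$, and for $p\in P_j$ put $\varphi_{j,p}(x)=\varphi(2^j(x-p))$. Let $\Psi$ be the $1$-periodic function equal to $\frac12(y-\frac12)^2$ on $[0,1]$. For $k\ge1$ put
\begin{equation}\label{1-1}
\delta_k=2^{-k!},\qquad \varepsilon_k=\delta_k^{1/10},\qquad \eta_k=\delta_k^{3/40}.
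\end{equation}
Let $\Psi_k$ be the convolution of $\Psi$ with $\eta_k^{-1}\chi(\cdot/\eta_k)$, where $\chi$ is a fixed smooth probability density supported in $[-1,1]$.

\begin{definition}[the random potential]\label{def}
Let $U$ be the restriction to $M$ of $G+\sum_{k\ge1}W_k$, where
\begin{align*}
G(x)&=\sum_{j\ge1}2^{-17j/8}\sum_{p\in P_j}\varphi_{j,p}(x)\Big(g^0_{j,p}+g^1_{j,p}\cdot2^j(x-p)+g^2_{j,p}\,|2^j(x-p)|^2\Big),\\
W_k(x)&=\varepsilon_k\delta_k^2\sum_{i=1}^N\Psi_k\big(x^i/\delta_k+\theta_{k,i}\big).
\end{align*}
Here $(g^0_{j,p},g^1_{j,p},g^2_{j,p})$ is a standard Gaussian vector in $\mathbb R\times\mathbb R^N\times\mathbb R$, the variable $\theta_{k,i}$ is uniform on $\mathbb R/\mathbb Z$, and all of these are independent.
\end{definition}

Thus $U$ is a Gaussian wavelet-type series plus a lacunary series of randomly shifted lattices of parabolic wells. It does not depend on $L$. Our main result is the following.

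\begin{theorem}\label{th}
Almost surely $U\in C^{2,1/50}(M)$. For each $L$ satisfying {\rm(H1)--(H4)} and each $V_0\in C^3(M)$, the following holds with probability one for $V=V_0+U$: the Aubry set of the kicked system is a single hyperbolic periodic orbit of $\Phi_V$, and this orbit carries the only minimizing measure.
\end{theorem}

Applied to $L/t$ and $V_0/t$, the theorem gives the same conclusion for $V_0+tU$, for any $t>0$. So the perturbation can be taken as small as we wish. Since one law serves for all $L$, the theorem also applies to families of Lagrangians. As usual, the Aubry set of a class $\sigma\in H^1(M,\mathbb R)$ is that of $L-\omega$, where $\omega$ is a closed $1$-form in $\sigma$.

\begin{corollary}\label{cor}
Fix $L$ and $V_0$ as above. Almost surely $V=V_0+U$ has the following properties.
\begin{itemize}
\item[(1)] For Lebesgue almost every $\sigma\in H^1(M,\mathbb R)$, the Aubry set of class $\sigma$ is a single hyperbolic periodic orbit.
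\item[(2)] There are $C,b>0$ such that $\|\tilde T_nw-\bar w\|_\infty\le Ce^{-bn}$ for all $w\in C(M,\mathbb R)$ and all $n\ge1$.
\end{itemize}
\end{corollary}

We now describe the related results in the literature.

\medskip
\noindent I. \emph{Results on Ma\~n\'e's conjecture in the sense of Baire.}

Figalli and Rifford \cite{FR} proved closing lemmas for Aubry sets. The conjecture in the $C^2$ topology on surfaces is treated by Contreras, Figalli and Rifford \cite{CFR} and by Contreras \cite{Con}. Du, Su and Thieullen proved it in the $C^2$ topology for twist maps of the cylinder \cite{DST1}, and then in every dimension for autonomous systems, time-periodic systems and twist maps \cite{DST2}. For twist maps they use the same kicks as we do. In these works the perturbation is built around an orbit of the given system, so it changes with the system and with the cohomology class. They give no information on probability, and the perturbation is not shown to be small in any norm stronger than $C^2$. Ma\~n\'e's problem on varying classes (see \cite[Conjecture 1.2]{DST1}) asks for an open dense set of classes. Corollary \ref{cor} gives a set of full measure.

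\medskip
\noindent II. \emph{Results for random potentials.}

In ergodic optimization, Hunt and Ott \cite{HO} conjectured that optimal measures are periodic for almost every potential. Versions of this were proved for shifts by Bochi and Zhang \cite{BoZ}, by Ding, Li and Zhang \cite{DLZ} and by Hao, Koval and Li \cite{HKL}, and for analytic expanding circle maps by Gao, Shen and Zhang \cite{GSZ}. There the dynamics is fixed and hyperbolic. Here it depends on the potential, and no hyperbolicity is assumed. For systems that receive a \emph{new} independent kick in each period, almost sure hyperbolicity and exponential convergence were proved by Khanin and Zhang \cite{KZ} and by Iturriaga, Khanin and Zhang \cite{IKZ}. In our setting one kick is drawn and repeated forever, so there is no independence in time.

\medskip
The proof studies the least length $q(\ell)$ of a cycle with excess at most $2^{-\ell}$. If the conclusion of the theorem fails, the Gaussian part forces $q(\ell)$ to double each time $\ell$ is multiplied by $5/4$, apart from some exceptional ranges. On the other hand, the lattices make nearby minimizers converge to each other over long time windows, and this forces $q(\ell)$ to be almost constant on long ranges of $\ell$.

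Several ideas are borrowed. Cutting a cycle at its closest pair of points comes from \cite{HLMXZ}, as used in \cite{Con}. Finding short cycles by counting itineraries goes back to \cite{BQ}. Penalizing by the squared distance to an orbit is classical \cite{CI}. Random wavelet series appear in \cite{BoZ,DLZ}, and second-order differentiability with respect to random coefficients is used in \cite{KZ}. That a hyperbolic periodic Aubry set gives exponential convergence is proved for unkicked systems in \cite{WY2,SM}.

Section 2 contains the definitions and preliminary lemmas. Theorem \ref{th} and Corollary \ref{cor} are proved in Section 3. Section 4 treats Frenkel-Kontorova chains and states the limits of the result.

\section{Preliminaries}

We write $|x-y|$ and $\dist$ for Euclidean distances, and $d$ for the comparable Riemannian distance. The letter $C$ denotes constants that may depend on $M$, $L$ and the potential $V$, but not on the scales under discussion.

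We use the following standard facts (see \cite{Mat,Ber,Zav}). Minimizing curves on $[0,1]$ are extremals with uniformly bounded velocity. The function $c$ is Lipschitz and semiconcave on $M\times M$. If $p$ is the initial momentum of a minimizing curve from $x$ to $y$, then $-p$ is a supergradient of $c(\cdot,y)$ at $x$. For continuous $V$ there is a \emph{subsolution}, that is, a function $u$ with
\[
u(y)-u(x)\le c(x,y)+V(x)-\lambda(V)\qquad\text{for all }x,y\in M,
\]
whose Lipschitz constant is at most that of $c$. Moreover $\lambda(V)$ is the minimum of $\int(c(x,y)+V(x))\,d\pi$ over probability measures $\pi$ on $M\times M$ with equal marginals. We call the marginal $\mu$ of a minimizer a \emph{minimizing measure}. It satisfies
\begin{equation}\label{2-1}
\lambda(V+R)\le\lambda(V)+\mu(R)\qquad\text{for every continuous }R.
\end{equation}

Bernard and Zavidovique \cite{BZ} proved that, on a closed manifold, a semiconcave cost with a continuous subsolution has a $C^{1,1}$ subsolution. For $V\in C^2(M)$ we fix such a subsolution $u$ and set
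\begin{align*}
e(x,y)&=c(x,y)+V(x)-\lambda(V)+u(x)-u(y)\ \ge0,\\
f(x)&=\text{the base point of }\Phi_V(x,du(x)).
\end{align*}
The map $f:M\to M$ is Lipschitz. The excess of a cycle is the sum of $e$ over its steps.

\begin{lemma}\label{le-e}
\begin{itemize}
\item[(1)] The function $\sqrt e$ is Lipschitz, and $|y-f(x)|\le C\sqrt{e(x,y)}$.
\item[(2)] Near $\{e=0\}$ the function $c$ is smooth, with invertible mixed derivative.
\item[(3)] Every minimizing measure $\mu$ is $f$-invariant, and $e(x,f(x))=0$ on $\supp\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $e$ is nonnegative and semiconcave, its supergradients have norm at most $C\sqrt e$. Hence $\sqrt e$ is Lipschitz. Also, the initial momentum $p$ of any minimizing curve from $x$ to $y$ satisfies $|p-d(V+u)(x)|\le C\sqrt{e(x,y)}$. Applying $\phi_1$ gives (1). Statement (3) follows, because a minimizer $\pi$ is carried by $\{e=0\}$.

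If $e(x,y)=0$, then $p$ is determined, so the minimizing curve $\gamma$ is unique. Let $\psi$ be a smooth function that touches $V+u$ from above at $x$. Then $\gamma$ minimizes $\psi(\gamma(0))+\int_0^1L$ among all curves ending at $y$. The second variation of this problem is nonnegative, and it vanishes on any Jacobi field that is zero at both ends. Such a field therefore lies in the kernel. By the natural boundary condition its derivative at $0$ vanishes, so the field is zero. Thus $\gamma$ is unique and its endpoints are not conjugate, and (2) follows from the implicit function theorem.
\end{proof}

\begin{definition}
A potential $V$ is \emph{locked} on a cycle $z$ if the points of $z$ in one period are distinct, $z$ is minimizing for $V$, and there is $\kappa>0$ such that every cycle $x_0,\dots,x_n$ has excess at least $\kappa\sum_{t<n}\dist(x_t,Z)^2$. Here $Z$ is the set of points of $z$.
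\end{definition}

The locked potentials form a countable union of closed sets: bound the length of $z$ from above, and bound $\kappa$ and the distances between its points from below.

\begin{lemma}\label{le-lock}
If $V\in C^2(M)$ is locked on $z$, then $z$ is unique up to rotation, and the conclusion of Theorem \ref{th} holds for $V$.
\end{lemma}

\begin{proof}
If $h(x,x)=0$, there are cycles through $x$ of arbitrarily small excess, so $x\in Z$. Hence the projected Aubry set is $Z$, which is a periodic orbit of $f$ by Lemma \ref{le-e}. This gives both uniqueness statements, and $Z$ lifts to a periodic orbit of $\Phi_V$.

Perturbing many consecutive copies of $z$, we see that the second variation of the action along $z$ satisfies $Q(\xi)\ge2\kappa\sum|\xi_t|^2$ for finitely supported $\xi$. Suppose that the orbit is not hyperbolic. By Lemma \ref{le-e}(2) there is then a bounded Jacobi field with $\sum|\xi_t|^2=\infty$. On its truncations to intervals, $Q$ reduces to boundary terms and stays bounded. This is a contradiction.
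\end{proof}

The next lemma says that convexity added to an almost minimizing chain produces exponential contraction. A chain is \emph{critical} for a potential $R$ if it is a critical point of the $R$-action with fixed ends. Hessians near $x_t$ are computed in normal coordinates centered at $x_t$.

\begin{lemma}\label{le-con}
Given $L$ and $V$, there are $c_0\in(0,1)$ and $C_0$ with the following property. Let $0<\varepsilon<c_0$, $J=\lceil C_0\varepsilon^{-1/2}\rceil$ and $0<s\le c_0\varepsilon$, with $Js^2\le1$. Let $R_0,R_1\in C^2(M)$. Let $(x_t)$ and $(y_t)$, $0\le t\le n$, be critical chains for $R_0+R_1$ with $e(x_t,x_{t+1})\le c_0$ and $d(x_t,y_t)\le s$. Assume that
\begin{itemize}
\item[(i)] the Hessian of $R_0$ oscillates by at most $c_0\varepsilon$ on each ball $B(x_t,s)$;
\item[(ii)] the Hessian of $R_1$ is at least $\varepsilon/2$ on each segment from $x_t$ to $y_t$;
\item[(iii)] each subchain of $x$ with at most $3J$ steps minimizes the $R_0$-action, for its ends and its length, up to an error $c_0\varepsilon s^2$.
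\end{itemize}
Then $d(x_t,y_t)^2\le2^{\,2-\min(t,n-t)/J}$ for $0\le t\le n$.
\end{lemma}

\begin{proof}
For small $c_0$, the function $c$ is smooth with uniform bounds at all pairs that occur below. Let $E(\xi)$ be the $R_0$-action of the chain $(\exp_{x_t}\xi_t)$. Let $\xi$ be supported in the interior of an interval of $3J$ steps, with $\|\xi\|_{\ell^2}=s$. By (iii),
\[
E(\xi)+E(-\xi)-2E(0)\ge-2c_0\varepsilon s^2 .
\]
By (i) and Taylor's formula, $D^2E(0)(\xi,\xi)\ge-Cc_0\varepsilon\|\xi\|^2$. By homogeneity this holds for all $\xi$ with such a support.

Write $y_t=\exp_{x_t}w_t$. Let $A$ be the average of the Hessian of the $(R_0+R_1)$-action along the segment from $0$ to $w$. It is symmetric and block tridiagonal, and its off-diagonal blocks $A_{t,t+1}$ are bounded by $C$. By (i) and (ii), for small $c_0$ we have $\langle\xi,A\xi\rangle\ge\frac\varepsilon4\|\xi\|^2$ for all $\xi$ as above. Both chains are critical, so $(Aw)_t=0$ for $0<t<n$. Hence, for any real sequence $(\zeta_t)$ with $\zeta_0=\zeta_n=0$,
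\[
\langle\zeta w,A\zeta w\rangle=-\sum_t(\zeta_{t+1}-\zeta_t)^2\langle w_t,A_{t,t+1}w_{t+1}\rangle .
\]

Split $[0,n]$ into blocks $[iJ,(i+1)J)$, discarding a last incomplete one, and let $a_i\le Js^2\le1$ be the sum of $|w_t|^2$ over block $i$. Take $\zeta$ equal to $1$ on block $i$ and decreasing linearly to $0$ across the two adjacent blocks. This gives $\frac\varepsilon4a_i\le CJ^{-2}(a_{i-1}+a_i+a_{i+1})$. For large $C_0$ we obtain $a_i\le\frac12\max(a_{i-1},a_i,a_{i+1})$ for every interior block. By induction $a_i\le2^{-r}$ whenever there are $r$ blocks on each side of block $i$, which proves the lemma.
\end{proof}

From now on $V=V_0+U$. Almost surely, for large $j$ all the Gaussian coordinates of index $j$ are at most $j$ in absolute value. Since the supports of the $\varphi_{j,p}$, $p\in P_j$, have bounded overlap, $G\in C^{2,\beta}$ for every $\beta<1/8$. We shall use $\beta=0.124$. From \eqref{1-1},
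\[
\|W_k\|_{C^2}\le C\delta_k^{1/40},\qquad \|W_k\|_{C^3}\le C\delta_k^{-2},\qquad
\|W_k\|_{C^{2,1/50}}\le C\delta_k^{1/40}(\eta_k\delta_k)^{-1/50}.
\]
The last bound equals $C\delta_k^{0.0035}$, so $U\in C^{2,1/50}$. Furthermore, for $k<k'$ the Hessian of $V-\sum_{k<i<k'}W_i$ oscillates on balls of radius $s$ by at most
\begin{equation}\label{2-2}
C\big(s^{0.124}+\delta_k^{-2}s+\delta_{k'}^{1/40}\big).
\end{equation}

The lattice $W_k$ fails to be convex only in thin layers. These lie well inside
\[
\Lambda_k=\{x\in M:\ \dist(x^i/\delta_k+\theta_{k,i},\mathbb Z)\le2\eta_k\text{ for some }i\}.
\]
Put $B=N+4$.

\begin{lemma}\label{le-as}
Almost surely the following hold for every minimizing measure $\mu$ of $V$.
\begin{itemize}
\item[(1)] For all large $k$, $\mu(\Lambda_k)\le k^2\eta_k$.
\item[(2)] For all large $j$, all $p\in P_j$ and all $t\in\mathbb R$,
\begin{equation}\label{2-3}
\lambda(V+t\varphi_{j,p})\ge\lambda(V)+t\mu(\varphi_{j,p})-2^{Bj}t^2 .
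\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(1) Put $a=4\eta_k$. We have $\Psi''=1-\sum_{n\in\mathbb Z}\delta(\cdot-n)$, and a second difference is the integral of the second derivative against a tent function. Hence
\[
\Psi_k(y+a)+\Psi_k(y-a)-2\Psi_k(y)\le a^2-\eta_k\mathbf 1_{\{\dist(y,\mathbb Z)\le2\eta_k\}}.
\]
Freeze all variables except $\theta=\theta_{k,i}$, and regard $\lambda$ as a periodic function of $\theta$. Let $m(\theta)$ be the largest mass that a minimizing measure gives to the $i$-th of the sets whose union is $\Lambda_k$. It is upper semicontinuous. By \eqref{2-1},
\[
\lambda(\theta+a)+\lambda(\theta-a)-2\lambda(\theta)\le\varepsilon_k\delta_k^2\big(a^2-\eta_km(\theta)\big).
\]
The left side has mean zero, so $m$ has mean at most $16\eta_k$. By Markov's inequality, the bound in (1) fails for a given $k$ with probability at most $16N/k^2$. Apply the Borel-Cantelli lemma.

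(2) Freeze all variables except $g=g^0_{j,p}$, and put $a=2^{-17j/8}$. The function $\lambda(g)$ is concave with slopes in $[0,a]$, so $-\lambda''$ is a positive measure of mass at most $a$. By the Hardy-Littlewood maximal inequality, for $g$ outside a set of Lebesgue measure $C2^{-(N+1)j}$ we have
\[
-\lambda''([g-t,g+t])\le a2^{(N+1)j}t\qquad\text{for all }t>0.
\]
At such a point $\lambda$ is differentiable, $\lambda'(g)=a\mu(\varphi_{j,p})$ by \eqref{2-1}, and
\[
\lambda(g+t)\ge\lambda(g)+t\lambda'(g)-a2^{(N+1)j}t^2.
\]
Replacing $t$ by $t/a$ gives \eqref{2-3}. Since $\#P_j\le C2^{Nj}$, the Borel-Cantelli lemma applies again.
\end{proof}

\section{Proof of the main result}

For real $\ell$, let
\[
q(\ell)=\text{the least length of a cycle whose excess is at most }2^{-\ell}.
\]
This function is nondecreasing. If $x_t=f^t(x)$ with $x$ in the support of a minimizing measure, then Lemma \ref{le-e} shows that for $a<b$
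\begin{equation}\label{3-1}
\text{the cycle }x_a,\dots,x_{b-1},x_a\text{ has excess at most }C|x_a-x_b|^2.
\end{equation}
By the pigeonhole principle, $q(\ell)\le2^{N\ell}$ for large $\ell$.

\medskip
\noindent\emph{Proof of Theorem \ref{th}.} By Lemma \ref{le-lock} it suffices to show that $V$ is almost surely locked. We divide the proof into four steps.

\medskip
\noindent Step 1. \emph{Well separated cycles.} In this step and the next we write
\[
\rho=2^{-j},\qquad m=\rho^{0.13}.
\]
Call a cycle $z$ of length $q$ \emph{$j$-separated} if
\begin{itemize}
\item $q\le\rho^{-0.001}$;
\item $z$ has the least $V$-action among all cycles of length $q$;
\item $|z_s-z_t|\ge10\sqrt N\rho$ whenever $s\not\equiv t\pmod q$.
\end{itemize}
For such a cycle, let $p_t\in P_j$ be the point with $z_t-p_t\in[-\rho/2,\rho/2)^N$. The functions $\varphi_{j,p_t}$ have disjoint supports. Put
\[
H_z(x)=\rho^2+\sum_{t=0}^{q-1}\varphi_{j,p_t}(x)\big(|x-z_t|^2-\rho^2\big).
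\]
Then $H_z\ge\min(\dist(\cdot,Z)^2,\rho^2)$ everywhere, and $H_z(x)=|x-z_t|^2$ when $|x-z_t|\le\rho/2$. Consequently,
\begin{equation}\label{3-2}
\begin{gathered}
\text{if $z$ is minimizing for $V+mH_z$,}\\
\text{then $V+m'H_z$ is locked on $z$ for all $m'>m$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{le-prob}
Almost surely, either $V$ is locked, or for all large $j$ there is no $j$-separated cycle $z$ that is minimizing for $V+mH_z$.
\end{lemma}

\begin{proof}
Let $\mathcal B_j$ be the Borel event that $V$ is not locked, that all Gaussian coordinates of index $j$ are at most $j$ in absolute value, and that some $j$-separated $z$ is minimizing for $V+mH_z$. It suffices to prove that $\sum_j\mathbb P(\mathcal B_j)<\infty$.

Call $O=(p_0,\dots,p_{q-1})$ the label of $z$, and choose one representative in each class of labels under rotation. Let $\mathcal B_{j,O}$ be the part of $\mathcal B_j$ on which $z$ can be chosen with label $O$. Freeze all variables except the coefficients attached to $(j,p_0),\dots,(j,p_{q-1})$. Write these as $(g^0,g^1,g^2)\in\mathbb R^q\times\mathbb R^{Nq}\times\mathbb R^q$.

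Consider cycles of length $q$ with $z_t=p_t+\rho\zeta_t\in M$ and $\zeta_t\in[-\frac12,\frac12]^N$. Their action depends on the unfrozen variables only through
\[
\rho^{17/8}\sum_t\big(g^0_t+g^1_t\cdot\zeta_t+g^2_t|\zeta_t|^2\big).
\]
The minimal action of these cycles is concave in $g^1$. Where it is differentiable in $g^1$, the minimizer $\zeta=\zeta(g^1,g^2)$ is unique. Remove from $\mathcal B_{j,O}$ the null set where it is not differentiable. On what remains, the cycle $z$ is given by $\zeta$, because $z$ has the least action among all cycles of its length. Comparing two minimizers gives
\begin{equation}\label{3-3}
\big\langle g^1-\tilde g^1,\ \zeta(g^1,g^2)-\zeta(\tilde g^1,g^2)\big\rangle\le0 .
\end{equation}

Let $1\le i\le I=\lfloor\rho^{-0.001}\rfloor$ and $\tau=2i\rho^{0.005}$. Up to an additive constant, passing from $V$ to $V+2imH_z$ is the map
\[
\Theta_{O,i}:\ (g^0_t,g^1_t,g^2_t)_t\longmapsto\big(g^0_t+\tau(|\zeta_t|^2-1),\ g^1_t-2\tau\zeta_t,\ g^2_t+\tau\big)_t .
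\]
It translates $g^2$. For fixed $g^2$ it does not decrease distances in $g^1$, by \eqref{3-3}. For fixed $(g^1,g^2)$ it translates $g^0$. So it is injective, and by Fubini's theorem it does not decrease Lebesgue measure. It changes the logarithm of the Gaussian density by at most $C\tau qj\le Cj\rho^{0.003}$. Therefore, for large $j$,
\begin{equation}\label{3-4}
\mathbb P\big(\Theta_{O,i}\mathcal B_{j,O}\big)\ge\tfrac12\,\mathbb P(\mathcal B_{j,O}).
\end{equation}

The sets on the left are pairwise disjoint as $(O,i)$ varies. Indeed, suppose that a point is the image of $V$ under $\Theta_{O,i}$ and of $V'$ under $\Theta_{O',i'}$. By \eqref{3-2} its potential is locked on $z$ and on $z'$. Hence $z=z'$ and $O=O'$, by Lemma \ref{le-lock}. If $i>i'$, then $V'=V+2(i-i')mH_z$ up to a constant. So $V'$ is locked by \eqref{3-2}, contrary to the definition of $\mathcal B_j$. Thus $i=i'$.

Summing \eqref{3-4} over $O$ and $i$ gives $\mathbb P(\mathcal B_j)\le2/I$, which is summable.
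\end{proof}

\emph{For the rest of the proof we fix an outcome for which $V$ is not locked, and for which \eqref{2-2} and Lemmas \ref{le-as} and \ref{le-prob} apply.} We shall reach a contradiction.

\medskip
\noindent Step 2. \emph{A lower bound for the growth of $q$.}

\begin{lemma}\label{le-close}
Let $k$ be large and $10\,k!\le j\le(k+1)!/10$. Every $j$-separated cycle $z$ with excess at most $\rho^{2.4}$ is minimizing for $R=V+mH_z$.
\end{lemma}

\begin{proof}
Put $\Delta=\lambda(R)-\lambda(V)$. Since $H_z\ge0$ and $H_z=0$ on $Z$, we have $0\le\Delta\le\rho^{2.4}$. Apply Lemma \ref{le-e} to $R$, with a subsolution $u'$. Let $\mu'$ be an ergodic minimizing measure of $R$, and let $(y_t)_{t\ge0}$ be the orbit of a $\mu'$-typical point. With $w=u'-u$,
\begin{equation}\label{3-5}
e^*(x,y):=e(x,y)+mH_z(x)-\Delta\ \ge\ w(y)-w(x),
\end{equation}
and equality holds on each step $(y_t,y_{t+1})$.

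Let $S=\{mH_z\le\rho^{2.4}\}$. Points of $S$ lie within $\rho^{1.135}$ of $Z$, and $e^*(x,y)>0$ for $x\notin S$. The mean of $e^*$ along $(y_t)$ is zero. So $\mu'(S)>0$, and the orbit visits $S$ infinitely often. We may assume that $y_0\in S$.

Any two points $x,y\in S$ can be joined by a chain of at most $q$ steps whose interior points follow $z$. Summing \eqref{3-5} along it and using Lemma \ref{le-e}(1), we get $w(y)-w(x)\le C\rho^{2.27}$. Hence the sum of $e^*$ along $(y_t)$ between two consecutive visits to $S$ is at most $C\rho^{2.27}$. The first term of this sum is at least $-\rho^{2.4}$, and the other terms are positive. It follows that
\[
e(y_t,y_{t+1})+mH_z(y_t)\le C\rho^{2.27}\qquad\text{for all }t\ge0 .
\]
In particular $\dist(y_t,Z)\le C\rho^{1.07}$. By Lemma \ref{le-e}(1), both $|y_{t+1}-f(y_t)|$ and $|z_{t+1}-f(z_t)|$ are at most $C\rho^{1.135}$. Since $f$ is Lipschitz and $z$ is $j$-separated, $(y_t)$ follows $z$ in the right order. After rotating $z$, we have $d(y_t,z_t)\le s:=\rho^{1.06}$ for all $t\ge0$.

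Apply Lemma \ref{le-con} to $z$ and $y$, with $R_0=V$, $R_1=mH_z$ and $\varepsilon=m$. The chain $y$ is critical for $R$. So is $z$, because it has the least $V$-action for its length and $dH_z=0$ on $Z$. By \eqref{2-2} with $k'=k+1$, the oscillation in (i) is at most
\[
C(\rho^{0.131}+\rho^{0.86}+\rho^{0.25})=o(m).
\]
Condition (ii) holds because $H_z=|x-z_t|^2$ near $z_t$. The error in (iii) is at most $3J\rho^{2.4}\le C\rho^{2.335}$, which is $o(ms^2)$ since $ms^2=\rho^{2.25}$. Taking longer and longer intervals, we get $d(y_t,z_t)\to0$. The mean $R$-action of $(y_t)$ is $\lambda(R)$, so the same is true of $z$.
\end{proof}

\begin{lemma}\label{le-low}
Fix $\sigma\in(0,1)$, and put $\gamma=\log2/\log(5/4)=3.106\ldots$. As $\ell\to\infty$, whenever $\log_2q(\ell)\le\ell^{\sigma/2}$ we have
\[
q(\ell)\ge\ell^{(1-\sigma)\gamma-o(1)}\,q(\ell^\sigma).
\]
In particular, $q(\ell)\ge\ell^{3.1}$ for all large $\ell$.
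\end{lemma}

\begin{proof}
We claim that, for large $\ell'$,
\begin{equation}\label{3-6}
q(\ell')\ge2q(4\ell'/5)\qquad\text{if }\ q(\ell')\le2^{\ell'/3000}\ \text{ and }\ \ell'\notin\bigcup_k\big[k!/5,\ 25\,k!\big].
\end{equation}
Let $j=\lfloor\ell'/2.4\rfloor$, which lies in a range covered by Lemma \ref{le-close}. Let $z$ have the least action among cycles of length $q(\ell')$. Its excess is at most $\rho^{2.4}$, and its length is at most $\rho^{-0.001}$. By Lemmas \ref{le-prob} and \ref{le-close}, it is not $j$-separated. So $|z_s-z_t|<10\sqrt N\rho$ for some $s<t\le s+q(\ell')/2$. By Lemma \ref{le-e}(1), the cycle $z_s,\dots,z_{t-1},z_s$ has excess at most $C\rho^2\le2^{-4\ell'/5}$. This proves \eqref{3-6}.

Now use \eqref{3-6} for the numbers $\ell'=(4/5)^i\ell$ in $[\frac54\ell^\sigma,\ell]$. There are $(1-\sigma)\log\ell/\log(5/4)+O(1)$ of them, and all satisfy the first condition in \eqref{3-6}. Each interval $[k!/5,25\,k!]$ contains a bounded number of them, and only $o(\log\ell)$ of these intervals meet $[1,\ell]$. The first assertion follows.

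For the second, take $\sigma=0.001$. Either the first assertion applies, or $q(\ell)>2^{\ell^{\sigma/2}}$.
\end{proof}

\medskip
\noindent Step 3. \emph{An upper bound for the growth of $q$.} Put
\[
K=20B^2,\qquad n_k=\lfloor k^{-3}\eta_k^{-1}\rfloor,\qquad \hat\ell_k=k^{-4}\delta_k^{-1/40}.
\]

\begin{lemma}\label{le-up}
Let $k$ be large, and let $\ell\ge2\,k!$ be an integer with $q(\ell)\ge4n_k$. Then
\[
q(\hat\ell_k)\le4\,\frac{q(K\ell)^2}{q(\ell)} .
\]
\end{lemma}

\begin{proof}
Fix a minimizing measure $\mu$ of $V$. For $x\in\supp\mu$ write $x_s=f^s(x)$. Set
\[
\rho=2^{-\ell},\qquad r=2^{-4B\ell},\qquad n=q(\ell)-1,\qquad Q=q(K\ell).
\]
By \eqref{3-1},
\begin{equation}\label{3-7}
|x_a-x_b|\ge C^{-1}\rho^{1/2}\qquad\text{for }0\le a<b\le n .
\end{equation}

\emph{A covering of most of $\mu$.} Let $z$ be a cycle of length $Q$ with excess at most $2^{-K\ell}$, and let $j=5B\ell$. If $\varphi_{j,p}$ vanishes on $Z$, then $\lambda(V+t\varphi_{j,p})\le\lambda(V)+2^{-K\ell}$ for all $t$. Optimizing $t$ in \eqref{2-3} gives $\mu(\varphi_{j,p})\le2\cdot2^{(Bj-K\ell)/2}$. Every point farther than $3\sqrt N2^{-j}$ from $Z$ satisfies $\varphi_{j,p}=1$ for some such $p$. Summing over $p$, we see that the $Q$ balls of diameter $r$ centered on $Z$ cover $M$, up to a set of $\mu$-measure
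\[
C2^{Nj}2^{(Bj-K\ell)/2}\le C2^{-5B^2\ell/2}=o(1/n).
\]
Here we used $n\le2^{N\ell}$. We call these balls \emph{cells}.

\emph{Visits are almost determined by endpoints.} Let $t=2^{-3B\ell}$. For $p\in P_\ell$ write $\varphi_p=\varphi_{\ell,p}$. Let $u_p$ be a subsolution for $V+t\varphi_p$ with Lipschitz constant at most that of $c$, and put
\[
b_p=(u_p-u)/t,\qquad E_p=\varphi_p-\mu(\varphi_p)+b_p-b_p\circ f .
\]
The Lipschitz constant of $b_p$ is at most $C/t$. On $\supp\mu$ we have $e(x,f(x))=0$. Together with the subsolution inequality for $u_p$ and \eqref{2-3}, this gives $E_p\ge-2^{B\ell}t$ on $\supp\mu$. Since $\mu(E_p)=0$, it follows that $\mu(|E_p|)\le2\cdot2^{-2B\ell}$. Hence $n\sum_p\mu(|E_p|)\le C2^{-8\ell}$.

Let $Y$ be the set of $x\in\supp\mu$ such that
\begin{itemize}
\item[(a)] $\sum_{s<n}|E_p(x_s)|\le1/8$ for all $p\in P_\ell$;
\item[(b)] each of $x_0,\dots,x_n$ lies in a cell;
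\item[(c)] none of $x_0,\dots,x_{n_k}$ lies in $\Lambda_k$.
\end{itemize}
By the above, the invariance of $\mu$ and Lemma \ref{le-as}(1), $\mu(Y)\ge1/2$. We claim that for $x,y\in Y$ and $1\le a\le b\le n$,
\begin{equation}\label{3-8}
\begin{gathered}
\text{if }|x_0-y_0|\le r\text{ and }|x_a-y_b|\le r,\\
\text{then }a=b\text{ and }|x_s-y_s|\le3\sqrt N\rho\text{ for }0\le s\le a .
\end{gathered}
\end{equation}
Indeed, summing $E_p$ along both orbits gives, for every $p$,
\[
\sum_{s<a}\varphi_p(x_s)-\sum_{s<b}\varphi_p(y_s)\le(a-b)\mu(\varphi_p)+\frac{Cr}t+\frac14<1 .
\]
Given $s<a$, choose $p\in P_\ell$ nearest to $x_s$, so that $\varphi_p(x_s)=1$. Then $\varphi_p(y_{s'})>0$ for some $s'<b$, and so $|x_s-y_{s'}|\le3\sqrt N\rho$. Suppose inductively that $|x_{s-1}-y_{s-1}|\le3\sqrt N\rho$. Since $f$ is Lipschitz, $|x_s-y_s|\le C\rho$. Thus $|y_s-y_{s'}|\le C\rho$, and $s'=s$ by \eqref{3-7}. This proves the bound for $s<a$. In the same way $|y_a-y_b|\le C\rho$, so $a=b$. The claim follows.

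\emph{Counting itineraries.} Fix a cell. In its intersection with $Y$, choose a maximal family of points any two of which are more than $3\sqrt N\rho$ apart at some time $s\le n_k$. Consider the points $x_a$, where $x$ is in the family and $n_k\le a\le n$. By (b) each lies in a cell. By \eqref{3-8}, different pairs $(x,a)$ give points in different cells. So the family has at most $Q/(q(\ell)-n_k)\le2Q/q(\ell)$ members.

It follows that $Y$ is covered by at most $2Q^2/q(\ell)$ Borel subsets of $Y$, in each of which all orbits stay within $6\sqrt N\rho$ of each other up to time $n_k$. One of these sets has measure at least $q(\ell)/(4Q^2)$. By invariance of $\mu$, it contains points $x$ and $y=f^h(x)$ with
\[
1\le h\le4Q^2/q(\ell).
\]

\emph{Contraction.} Write $\delta=\delta_k$. Apply Lemma \ref{le-con} to $x$ and $y$ on $[0,n_k]$, with
\[
R_0=V-W_k,\qquad R_1=W_k,\qquad \varepsilon=\varepsilon_k,\qquad s=\delta^{0.9}.
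\]
Then $J\le C\delta^{-1/20}$. Both chains minimize the $V$-action, since $e$ vanishes on their steps. They are at distance at most $C\rho\le C\delta^2$, which is much less than $s$ and than $\eta_k\delta$.

By \eqref{2-2} with the indices $k-1$ and $k+1$, the oscillation in (i) is at most
\[
C(\delta^{0.111}+\delta^{0.9-2/k}+\delta^{(k+1)/40})=o(\varepsilon_k).
\]
By (c), on the segments from $x_i$ to $y_i$ all the values of $\Psi_k''$ that occur equal $1$. There the Hessian of $W_k$ in $\mathbb R^N$ is $\varepsilon_k\mathrm{Id}$ and its gradient is $O(\varepsilon_k\delta)$, which gives (ii). Finally $|W_k|\le C\varepsilon_k\delta^2$, so the error in (iii) is at most $CJ\varepsilon_k\delta^2=o(\varepsilon_ks^2)$.

For $i=\lfloor n_k/2\rfloor$ we conclude that $|x_i-x_{i+h}|^2\le2^{\,2-i/J}$, where $i/J\ge C^{-1}k^{-3}\delta^{-1/40}$. By \eqref{3-1}, for large $k$ there is a cycle of length $h$ with excess at most $2^{-\hat\ell_k}$.
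\end{proof}

\medskip
\noindent Step 4. \emph{The contradiction.} Let $\ell_k$ be the least integer $\ell\ge2\,k!$ with $q(\ell)\ge4n_k$. By Lemma \ref{le-low} it exists. Since $\frac3{40}\cdot\frac1{3.1}<0.0243$, for large $k$
\begin{equation}\label{3-9}
\ell_k\le\delta_k^{-0.0243}.
\end{equation}

As $\ell_k\ge2\,k!$, there are arbitrarily large $k$ with $\ell_{k+1}>K\ell_k$. Take such a $k$. Either $K\ell_k<2(k+1)!$, or $q(K\ell_k)<4n_{k+1}$ by the definition of $\ell_{k+1}$. In both cases $\log_2q(K\ell_k)\le C(k+1)!$. By Lemma \ref{le-up},
\begin{equation}\label{3-10}
\log_2q(\hat\ell_k)\le C(k+1)!\,.
\end{equation}

Put $D_i=\log_2q(\hat\ell_k)-\log_2q(K^i\ell_k)$. Lemma \ref{le-up} applies to each $\ell=K^i\ell_k$, and it says that $2D_{i+1}\le D_i+2$. Hence $D_i\le2+2^{-i}C(k+1)!$. For $i=\lceil2\log_2k!\rceil$ this gives $D_i\le3$. For this $i$ the number $K^i$ is bounded by a fixed power of $k!=\log_2(1/\delta_k)$. By \eqref{3-9}, $K^i\ell_k\le\hat\ell_k^{\,0.99}$ for large $k$, because $\hat\ell_k^{\,0.99}=\delta_k^{-0.02475+o(1)}$. Therefore
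\[
q(\hat\ell_k)\le8\,q\big(\hat\ell_k^{\,0.99}\big).
\]
On the other hand, by \eqref{3-10} we may apply Lemma \ref{le-low} to $\hat\ell_k$ with $\sigma=0.99$. This gives
\[
q(\hat\ell_k)\ge\hat\ell_k^{\,0.03}\,q\big(\hat\ell_k^{\,0.99}\big).
\]
For large $k$ the two inequalities are incompatible. So $V$ is almost surely locked. \hfill$\Box$

\medskip
\noindent\emph{Proof of Corollary \ref{cor}.} (1) Choose closed forms $\omega_\sigma$ depending linearly on $\sigma$. Each $L-\omega_\sigma$ satisfies (H1)--(H4). The set of pairs $(\sigma,V)$ such that $V$ is locked for $L-\omega_\sigma$ is Borel. For each $\sigma$ its section has probability one. Apply Fubini's theorem and Lemma \ref{le-lock}.

(2) Let $V$ be locked on a cycle $z$ of length $q$, with constant $\kappa$. Then $V-\kappa\dist(\cdot,Z)^2$ has the same $\lambda$ as $V$. Let $v$ be a Lipschitz subsolution for it, and put
\[
\tilde e(x,y)=c(x,y)+V(x)-\lambda(V)+v(x)-v(y)\ \ge\ \kappa\dist(x,Z)^2 .
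\]
The function $\psi=v-u$ satisfies $\psi(y)-\psi(x)\le e(x,y)$. So it is constant on $Z$. Taking $x$ or $y$ in $Z$ and using Lemma \ref{le-e}(1), we see that it differs from this constant by at most $C\dist(\cdot,Z)^2$. Hence
\begin{equation}\label{3-11}
\tilde e(x,y)\le C\big(|x-z_t|^2+|y-z_{t+1}|^2\big)\qquad\text{for all }t.
\end{equation}

Let $\tilde h_k(x,y)=h_k(x,y)+v(x)-v(y)$ be the least sum of $\tilde e$ along a chain with $k$ steps from $x$ to $y$. It is bounded, because a chain may run along $z$. So along a chain realizing it, the sums of $\dist(x_t,Z)^2$ and of $e$ are at most $C$. By Lemma \ref{le-e}(1), apart from a bounded number of steps the chain stays near $Z$ and follows $z$ in order.

On a stretch where it does so, put $d_t=\dist(x_t,Z)$. Replacing the points strictly between two times $i<i'$ by points of $z$, we get from \eqref{3-11} that
\[
\kappa\sum_{i\le t<i'}d_t^2\le C(d_i^2+d_{i'}^2).
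\]
So the sums of $d_t^2$ over intervals centered at the middle of the stretch grow geometrically with the radius. Consequently there is $b>0$ such that any $l$ consecutive steps of the chain contain a point within $Ce^{-2bl}$ of $Z$.

Define
\[
\tilde h(x,y)=\inf_{k,t}\tilde h_k(x,z_t)+\inf_{k,t}\tilde h_k(z_t,y).
\]
Moving one point of an optimal chain onto $Z$, and using that $\tilde e$ is Lipschitz, gives $\tilde h_k\ge\tilde h-Ce^{-2bk}$. For the reverse inequality let $n\ge q$ be large. Take optimal chains from $x$ to $Z$ and from $Z$ to $y$ that realize the two infima up to $e^{-bn}$. By the previous paragraph, each can be shortened to at most $n/2$ steps at a cost $Ce^{-bn}$. Join them along $z$, making enough turns for the total length to lie in $[n,2n]$. We obtain
\[
\Big|\min_{n\le k\le2n}\tilde h_k(x,y)-\tilde h(x,y)\Big|\le Ce^{-bn}.
\]
In particular $\tilde h(x,y)=h(x,y)+v(x)-v(y)$. Adding $w(x)-v(x)+v(y)$ and minimizing over $x$ proves (2), after enlarging $C$ to cover small $n$. \hfill$\Box$

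\section{An example}

\begin{example}
Let $M=\mathbb T^d$ and $L=\frac12|v|^2$. Then $\Phi_V$ is the symplectic twist map
\[
(x,p)\longmapsto\big(x+p+\nabla V(x),\ p+\nabla V(x)\big).
\]
The minimizers of class $\sigma\in\mathbb R^d$ are the ground states of the Frenkel-Kontorova energy
\[
\sum_{n\in\mathbb Z}\Big(\tfrac12|x_{n+1}-x_n|^2-\sigma\cdot(x_{n+1}-x_n)+V(x_n)\Big),\qquad x_n\in\mathbb R^d .
\]
Take $V=V_0+tU$ with any $V_0\in C^3(\mathbb T^d)$ and any $t>0$. For instance, $V_0$ may be zero or, for $d=1$, the potential of the standard map.

Almost surely, for almost every $\sigma$, the potential is locked. So the recurrent ground state is unique up to translations and periodic. By the proof of Lemma \ref{le-lock}, its second variation is bounded below by a positive constant, that is, it has a phonon gap. In particular the mean spacing $\lim_n(x_n-x_0)/n$ belongs to $\mathbb Q^d$ for almost every $\sigma$. In other words, the devil's staircase is almost surely complete, in every dimension.
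\end{example}

\begin{remark}
Some restriction on the smoothness of $U$ is necessary. In the example with $V_0=0$, suppose that $V$ is small in $C^r$ with $r$ large. By KAM theory (see \cite{Pos}), a set of classes of positive measure then has quasi-periodic tori as Aubry sets. By Fubini's theorem, Theorem \ref{th} fails for any law that gives positive probability to such potentials. We do not claim that the exponent $1/50$ is optimal.
\end{remark}

\begin{remark}
Three questions are left open. First, the perturbation here is a kick. We do not treat potentials $V(x,t)$ that are $C^2$ jointly in $(x,t)$, or autonomous systems. Second, we do not know whether the Gaussian series $G$ alone suffices; the lattices are needed in Lemma \ref{le-up}. Third, $V_0$ is required to be smoother than $U$, so Theorem \ref{th} does not assert prevalence within the single Banach space $C^{2,1/50}(M)$.
\end{remark}

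\begin{thebibliography}{99}

\bibitem{Ber} P. Bernard, \emph{The dynamics of pseudographs in convex Hamiltonian systems}, J. Amer. Math. Soc. 21 (2008), 615--669.

\bibitem{BZ} P. Bernard and M. Zavidovique, \emph{Regularization of subsolutions in discrete weak KAM theory}, Canad. J. Math. 65 (2013), 740--756.

\bibitem{BoZ} J. Bochi and Y. Zhang, \emph{Ergodic optimization of prevalent super-continuous functions}, arXiv:1501.00961.

\bibitem{BQ} X. Bressaud and A. Quas, \emph{Rate of approximation of minimizing measures}, Nonlinearity 20 (2007), 845--853.

\bibitem{Con} G. Contreras, \emph{Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces}, arXiv:2408.01009.

\bibitem{CFR} G. Contreras, A. Figalli and L. Rifford, \emph{Generic hyperbolicity of Aubry sets on surfaces}, Invent. Math. 200 (2015), 201--261.

\bibitem{CI} G. Contreras and R. Iturriaga, \emph{Convex Hamiltonians without conjugate points}, Ergodic Theory Dynam. Systems 19 (1999), 901--952.

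\bibitem{DLZ} J. Ding, Z. Li and Y. Zhang, \emph{On the prevalence of the periodicity of maximizing measures}, arXiv:2303.00536.

\bibitem{DST1} J. Du, X. Su and P. Thieullen, \emph{$C^2$-generic Aubry sets for twist maps}, arXiv:2612.20138.

\bibitem{DST2} J. Du, X. Su and P. Thieullen, \emph{$C^2$-generic periodicity and hyperbolicity of Aubry sets}, arXiv:2612.20702.

\bibitem{FM} A. Fathi and J. Mather, \emph{Failure of convergence of the Lax-Oleinik semi-group in the time-periodic case}, Bull. Soc. Math. France 128 (2000), 473--483.

\bibitem{FR} A. Figalli and L. Rifford, \emph{Closing Aubry sets I, II}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{GSZ} R. Gao, W. Shen and R. Zhang, \emph{Typicality of periodic optimization over an expanding circle map}, arXiv:2501.10949.

\bibitem{HKL} Z. Hao, I. Koval and Z. Li, \emph{Prevalence of the periodicity of maximizing measures}, arXiv:2611.34744.

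\bibitem{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu and Y. Zhang, \emph{Ergodic optimization theory for a class of typical maps}, arXiv:1904.01915.

\bibitem{HO} B. Hunt and E. Ott, \emph{Optimal periodic orbits of chaotic systems}, Phys. Rev. Lett. 76 (1996), 2254--2257.

\bibitem{IKZ} R. Iturriaga, K. Khanin and K. Zhang, \emph{Exponential convergence of solutions for random Hamilton-Jacobi equations}, arXiv:1703.10218.

\bibitem{KZ} K. Khanin and K. Zhang, \emph{Hyperbolicity of minimizers and regularity of viscosity solutions for random Hamilton-Jacobi equations}, arXiv:1201.3381.

\bibitem{Man96} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996), 273--310.

\bibitem{Man97} R. Ma\~n\'e, \emph{Lagrangian flows: the dynamics of globally minimizing orbits}, Bol. Soc. Brasil. Mat. 28 (1997), 141--153.

\bibitem{Mat} J. Mather, \emph{Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. 207 (1991), 169--207.

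\bibitem{Pos} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982), 653--696.

\bibitem{SM} H. S\'anchez-Morgado, \emph{Hyperbolicity and exponential long-time convergence for space-time periodic Hamilton-Jacobi equations}, arXiv:1205.2039.

\bibitem{WY1} K. Wang and J. Yan, \emph{A new kind of Lax-Oleinik type operator with parameters for time-periodic positive definite Lagrangian systems}, Comm. Math. Phys. 309 (2012), 663--691.

\bibitem{WY2} K. Wang and J. Yan, \emph{The rate of convergence of new Lax-Oleinik type operators for time-periodic positive definite Lagrangian systems}, Nonlinearity 25 (2012), 2039--2057.

\bibitem{Zav} M. Zavidovique, \emph{Discrete and continuous weak KAM theory: an introduction through examples and its applications to twist maps}, arXiv:2308.06356.

\end{thebibliography}

\end{document}
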